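\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\ep{\varepsilon}
\def\vf{\varphi}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\covol}{\operatorname{covol}}

\begin{document}

\title{A Lower Bound for the Covering Radius of a Random Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho(L)$ be the covering radius of a random lattice $L\subset\R^d$ of covolume one, and let $\upsilon_d$ be the volume of the unit ball. We prove that, with probability tending to one as $d\to\infty$, the covering density $\upsilon_d\rho(L)^d$ exceeds $\frac12 d\log d-9d\log\log d$. This raises, for almost all lattices, the linear lower bound of Coxeter, Few and Rogers to the asymptotic density of the thinnest known coverings of space by balls. More precisely, for every density $\theta$ up to this threshold, the balls centered at a typical lattice leave uncovered a fraction at least $e^{-\theta-6d}$ of space. As a consequence we obtain the same lower bound for random rank-one lattice point sets on the torus.
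\end{abstract}

\maketitle

\section{Introduction and Notation}

The aim of this paper is to estimate from below the size of the largest hole in a random lattice of high dimension. The \emph{covering radius} and the \emph{covering density} of a lattice $L\subset\R^d$ are
$$
\rho(L):=\sup_{y\in\R^d}\min_{v\in L}|y-v|,\qquad \Theta(L):=\frac{\upsilon_d\,\rho(L)^d}{\covol(L)},
$$
where $\upsilon_d$ is the volume of the unit ball. The lattices of covolume one form the space $\mathrm{SL}_d(\R)/\mathrm{SL}_d(\Z)$, which carries a unique invariant probability measure. By a \emph{random lattice} we mean one with this distribution. We study $\Theta(L)$ as $d\to\infty$.

For independent points the cost of randomness is well understood. Reznikov and Saff \cite{RS} proved that $N$ independent uniform points $X_N$ on the sphere $\mathbb{S}^d$ satisfy
\begin{equation}\label{rs}
\E\rho(X_N,\mathbb{S}^d)\sim\left(\frac{\mathcal{H}_d(\mathbb{S}^d)}{\upsilon_d}\cdot\frac{\log N}{N}\right)^{1/d},\qquad N\to\infty .
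\end{equation}
Thus such points cover with density about $\log N$, whereas the best density is bounded in $N$. A random lattice is the standard random configuration that avoids this loss. Its covering density has a distribution that depends only on $d$, and it is natural to ask what replaces the factor $\log N$.

This question is tied to the classical problem of the thinnest covering of $\R^d$ by equal balls. Coxeter, Few and Rogers \cite{CFR} showed in 1959 that every such covering has density at least $(e^{-3/2}+o(1))d$. Rogers \cite{R57} constructed coverings of density $(1+o(1))d\log d$, and Dumer \cite{Du} lowered the constant to $\frac12$. Bukh, Gao, Liu, Pikhurko and Sun \cite{BGLPS} proved that periodic sets of independent random centers cannot improve Dumer's constant. Lattices have been much harder to analyze. Ordentlich, Regev and Weiss \cite{ORW} proved that a random lattice has $\Theta(L)=O(d^2)$ with probability close to one. After the nearly sharp bounds of Li and Liu \cite{LL}, it was shown in \cite{O1} that every convex body has a lattice covering of density $O(d\log d)$, and in \cite{O2} that some convex bodies require this order. For the ball, we know of no published lower bound on $\Theta(L)$ better than that of \cite{CFR}, even for a typical lattice. In particular, it has remained possible that a random lattice covers with density $O(d)$.

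The difficulty is that a lattice is determined by $d$ of its vectors. The mean value formulas of the geometry of numbers make about $d$ lattice points behave independently. With their help Rogers \cite{R58} and Schmidt \cite{S58} showed that the probability of avoiding a set of volume $\theta$ is close to the Poisson value for $\theta$ up to a constant multiple of $d$. A hole of volume $d\log d$ has to exclude many more than $d$ points at once.

Our main result is that almost all lattices have such holes:
\begin{equation}\label{goal}
\P\left[\Theta(L)\geqslant\left(\tfrac12-\ep\right)d\log d\right]\to1\quad\text{as } d\to\infty,\ \text{ for every }\ep>0 .
\end{equation}
So the logarithm is present for random lattices too, and they cannot improve on Dumer's bound.

To prove \eqref{goal} we write the random lattice as $gL$, where $L$ is random and $g$ is a small independent Gaussian shear. The mean value formula is used only to show that the points of $L$ near a ball are in quantitative general position, which involves fewer than $d$ points at a time. The shear has $d^{2-o(1)}$ parameters, and it moves the $d^{1+o(1)}$ relevant points in and out of the ball almost independently. A second moment argument in $g$ then produces holes with probability $e^{-o(d)}$. Gaussian concentration, followed by a small displacement of the center of the hole, raises this probability to $1-o(1)$.

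Several of these ideas come from elsewhere. Gaussian deformations were used by Klartag \cite{K} to construct dense lattice packings. The combination of a weak second moment bound with concentration is due to Frieze \cite{F}. Our general position condition is a weighted form of the restricted isometry property of Cand\`es and Tao \cite{CT}, and the displacement lemma is of the same kind as the representation theorem of Lyubarskii and Vershynin \cite{LV}.

The paper is arranged as follows. Section \ref{secmain} contains the main theorems, and Section \ref{sectorus} gives a consequence for finite point sets on the torus. Section \ref{secaux} collects the probabilistic estimates that we need, and Section \ref{secproofs} contains the proofs. We use the following notation.

\begin{itemize}
\item $B(x,r)$ is the closed Euclidean ball. For a vector, $|\cdot|$ is the Euclidean norm, and $\hat u:=u/|u|$. For a matrix, $\|\cdot\|$ is the operator norm, while $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the Hilbert--Schmidt inner product and norm.
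\item $\mu$ is the uniform probability measure on the torus $\R^d/L$.
\item $\vf$ and $\Phi$ are the standard normal density and distribution function.
\item The letter $c$ stands for a positive absolute constant whose value may change. All $o(1)$ terms refer to $d\to\infty$ and are uniform in the other parameters.
\end{itemize}

\section{Main Theorems for Random Lattices}\label{secmain}

In this section $L$ is a random lattice in $\R^d$, and $d_0$ is a sufficiently large absolute constant. Our first theorem is a quantitative form of \eqref{goal}.

\begin{theorem}\label{thmradius}
For every $d\geqslant d_0$,
$$
\P\left[\Theta(L)>\tfrac12 d\log d-9d\log\log d\right]\geqslant1-e^{-\sqrt d}.
$$
Consequently,
$$
\liminf_{d\to\infty}\frac{\E\,\Theta(L)}{d\log d}\geqslant\frac12 .
$$
\end{theorem}

We deduce it from an estimate for the uncovered volume. Place a ball of volume $\theta\cdot\covol(L)$ at each point of $L$, and let $V(L,\theta)$ be the $\mu$-measure of the set that these balls miss. For a Poisson process of centers this fraction of space equals $e^{-\theta}$. The next theorem shows that a typical lattice does no better, up to a factor $e^{O(d)}$.

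\begin{theorem}\label{thmvolume}
For every $d\geqslant d_0$ and every $\theta$ with $1\leqslant\theta\leqslant\frac12 d\log d-9d\log\log d$,
$$
\P\left[V(L,\theta)\geqslant e^{-\theta-6d}\right]\geqslant1-e^{-\sqrt d}.
$$
\end{theorem}

\begin{remark}
The constant $\frac12$ arises as follows. Moving the center of a ball by about $d^{-1/2}$ times its radius replaces a fixed proportion of the lattice points inside it. Hence the torus contains about $d^{d/2}$ essentially different centers. Each is uncovered with probability about $e^{-\theta}$, and the two quantities balance at $\theta=\frac12d\log d$.
\end{remark}

\begin{remark}
These are lower bounds for almost all lattices. We do not prove a matching upper bound here. Nor do we exclude exceptional lattices with much thinner coverings, so the theorems do not determine the order of the optimal covering density. No attempt was made to optimize $d_0$ or the constants $6$ and $9$.
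\end{remark}

\section{Covering Radii of Lattice Point Sets on the Torus}\label{sectorus}

Let $\mathbb{T}^d=\R^d/\Z^d$ carry the flat metric. For a prime $N$ and a nonzero $z\in\{0,\ldots,N-1\}^d$, the \emph{rank-one lattice point set} with generator $z$ is
$$
X_N(z):=\{jz/N \bmod \Z^d\colon j=0,\ldots,N-1\}.
$$
These are the node sets of lattice rules in numerical integration. The following statement is the counterpart of \eqref{rs} for a random generator.

\begin{corollary}\label{cortorus}
Let $d\geqslant d_0$, and let the generator $z$ be chosen uniformly. Then, as $N\to\infty$ through the primes,
$$
\liminf_{N\to\infty}\ \P\left[\rho(X_N(z),\mathbb{T}^d)>\left(\frac{\frac12d\log d-9d\log\log d}{\upsilon_d\,N}\right)^{1/d}\right]\geqslant1-e^{-\sqrt d}.
$$
\end{corollary}

\section{Auxiliary Estimates}\label{secaux}

We use four standard facts; see \cite{Le} and \cite{V}.

\begin{enumerate}[label={\upshape(F\arabic*)}]
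\item If $\omega$ is uniform on the unit sphere of $\R^n$, then $\E e^{\langle h,\omega\rangle}\leqslant e^{|h|^2/(2n)}$. In particular, $\P[|\langle e,\omega\rangle|>t]\leqslant2e^{-nt^2/2}$ for a unit vector $e$. If $\omega'$ consists of $m$ coordinates of $\omega$, then $\P[|\frac nm|\omega'|^2-1|>t]\leqslant2e^{-cmt^2}$ for $0<t<1$.
\item If $j\leqslant n$, the singular values of a standard Gaussian $n\times j$ matrix lie within $\sqrt j+t$ of $\sqrt n$, except with probability $2e^{-t^2/2}$.
\item If $\Gamma$ is a standard Gaussian vector and $\mathcal{E}$ is a Borel set, then $\P[\Gamma\in\mathcal{E}]\cdot\P[\dist(\Gamma,\mathcal{E})\geqslant t]\leqslant e^{-t^2/4}$.
\item The unit sphere of $\R^j$ has a $\frac14$-net with at most $9^j$ points. For any matrix $C$, the norm $\|C\|$ is at most twice the maximum of $\alpha^{\mathsf T}C\beta$ over such nets.
\end{enumerate}

We also need two remarks on block matrices. A matrix made of at most $q\times q$ blocks, each of norm at most $\ep$, has norm at most $q\ep$. Moreover, if $G$ is symmetric with zero diagonal and index set $S$, then
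\begin{equation}\label{decouple}
\|G\|\leqslant2\max_{I\subset S}\|G_{I,S\setminus I}\|.
\end{equation}
To see this, choose $I$ uniformly at random and keep only the entries joining $I$ to $S\setminus I$. The resulting matrix has norm $\|G_{I,S\setminus I}\|$ and expectation $G/2$.

\begin{defin}
A finite family of nonzero vectors $u$ is \emph{balanced} if the Gram matrix of the unit vectors $\hat u$ differs from the identity by at most $\frac14$ in operator norm.
\end{defin}

A balanced family is linearly independent, and its subfamilies are balanced. The first part of the next lemma allows us to detect a failure of this property on linearly independent vectors, which are the only ones that the mean value formula will control.

\begin{lemma}\label{lembalanced}
\begin{enumerate}[label={\upshape(\roman*)}]
\item Suppose that no two vectors of a family are parallel and that all its proper subfamilies are balanced. Then the family is linearly independent.
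\item Let $d$ be large and $j\leqslant d/\log d$. Then $j$ independent uniform unit vectors in a space of dimension $n\geqslant d/2$ are balanced, except with probability $e^{-cd}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that the family has $j\geqslant3$ members. Let $G$ be the Gram matrix of the unit vectors minus the identity, and let $G_i$ be $G$ with its $i$th row and column set to zero. Then $(j-2)G=\sum_iG_i$. Hence $\|G\|\leqslant\frac{j}{4(j-2)}<1$.

(ii) Realize the vectors as the normalized columns of a Gaussian matrix with extreme singular values $s_-\leqslant s_+$. Every column has length in $[s_-,s_+]$, so the normalized matrix has its singular values in $[s_-/s_+,s_+/s_-]$. Now apply (F2) with $t=\sqrt n/100$.
\end{proof}

\begin{lemma}\label{lembox}
Let $\xi$ be a centered Gaussian vector in $\R^n$ with covariance $\Sigma$, where $\|\Sigma-I\|\leqslant\ep\leqslant\frac12$, and let $\zeta$ be a standard Gaussian vector. If $\ell\geqslant1$ and $J\subset[-\ell,\ell]^n$ is a box, then
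$$
e^{-2\ep n\ell^2}\,\P[\zeta\in J]\leqslant\P[\xi\in J]\leqslant e^{2\ep n\ell^2}\,\P[\zeta\in J].
$$
\end{lemma}

\begin{proof}
On $J$, the logarithm of the ratio of the two densities is bounded in absolute value by $\frac12|\log\det\Sigma|+\frac12\|\Sigma^{-1}-I\|\,n\ell^2\leqslant\ep n+\ep n\ell^2$.
\end{proof}

Finally, we recall the Siegel--Rogers mean value formula \cite{R55,S57}. Let $L$ be a random lattice rescaled to covolume $1/\lambda$. If $1\leqslant j\leqslant d-1$ and $f\geqslant0$ is a Borel function on $(\R^d)^j$, then
\begin{equation}\label{rogers}
\E\sum_{\substack{v_1,\ldots,v_j\in L\\ \text{linearly independent}}}f(v_1,\ldots,v_j)=\lambda^j\int f .
\end{equation}

\begin{lemma}\label{lemmean}
With $L$, $j$, $f$ as above, let $x$ and $y$ be independent and uniform on $\R^d/L$. Then
$$
\E\sum_{\substack{u_1,\ldots,u_j\in(L-x)\cup(L-y)\\ \text{linearly independent}}}f(u_1,\ldots,u_j)\leqslant(2\lambda)^j\int f .
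$$
\end{lemma}

\begin{proof}
There are $2^j$ ways to assign the vectors to the two translates. Fix one, and choose a base vector in each translate that is used. Averaging over $x$ and $y$ turns the sums over the base vectors into integrals over $\R^d$, with a factor $\lambda$ for each. Every other $u_i$ is its base vector plus a vector of $L$. These vectors of $L$ are linearly independent when the $u_i$ are, so \eqref{rogers} applies to them.
\end{proof}

\section{Proofs}\label{secproofs}

\subsection{Preliminary objects}
Throughout, $d$ is large and
$$
\ell:=\log d,\quad m:=\left\lfloor \frac{d}{\ell^4}\right\rfloor,\quad T:=8\log\ell,\quad D:=\ell^{2/3},\quad n_0:=\lfloor d^{0.99}\rfloor,\quad \kappa:=\frac{d}{\sqrt{m(d-m)}}.
$$
Note that $\kappa^2\leqslant2\ell^4$. We fix $\theta$ with
\begin{equation}\label{thetarange}
1\leqslant\theta\leqslant\tfrac12d\ell-8d\log\ell
\end{equation}
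and rescale all lattices to covolume $\upsilon_d/\theta$, so that the unit balls have density $\theta$. Let $\Lambda$ be $\theta/\upsilon_d$ times Lebesgue measure. For every such lattice and every Borel $f\geqslant0$,
\begin{equation}\label{unfold}
\int\sum_{u\in L-x}f(u)\,d\mu(x)=\int f\,d\Lambda .
\end{equation}

Define the \emph{depth} and the \emph{weight} of $u\in\R^d$ by
$$
s(u):=\tfrac d2\left(|u|^2-1\right),\qquad w(u):=\max(s(u),0)+2\ell .
$$
Then
\begin{equation}\label{depthcount}
\Lambda\{s\leqslant t\}\leqslant\theta e^t\quad\text{for all } t\in\R .
\end{equation}
The weight of a set is the sum of the weights of its members. A set is \emph{light} if its weight is at most $d/\ell$. For $x\in\R^d/L$ put
$$
P_x:=\{u\in L-x\colon s(u)\leqslant D\},\qquad Q_x:=\{u\in L-x\colon s(u)\leqslant d^{3/5}\}.
$$
Vectors of $P_x$ have weight at most $3\ell$. Vectors of $Q_x$ have $|u|^2\leqslant1+2d^{-2/5}$.

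Write $u=(a,b)\in\R^{d-m}\times\R^m$, and associate with $u$ the matrix $F_u:=\kappa\,ab^{\mathsf T}$. For finite sets $I$ and $J$, let $C_{I,J}$ be the matrix with entries
$$
\langle F_u,F_{u'}\rangle=\kappa^2\langle a,a'\rangle\langle b,b'\rangle,\qquad u\in I,\ u'\in J .
$$
We call two distinct vectors \emph{aligned} if $\kappa^2|\langle b,b'\rangle|>d^{-1/6}$. If $|u|^2,|u'|^2\leqslant2$ and the direction of $u'$ is uniform, then (F1) gives
\begin{equation}\label{aligned}
\P[u\text{ and }u'\text{ are aligned}]\leqslant2\exp\left(-\frac{d^{2/3}}{32\ell^8}\right).
\end{equation}

For a $(d-m)\times m$ matrix $\Gamma$, define the volume-preserving shear
$$
g_\Gamma(a,b):=\left(a+\frac{\kappa\sqrt T}{d}\,\Gamma b,\ b\right).
$$
It changes the depth according to
\begin{equation}\label{shear}
s(g_\Gamma u)=s(u)+\sqrt T\,\langle\Gamma,F_u\rangle+\frac{T\kappa^2}{2d}\,|\Gamma b|^2 .
\end{equation}
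For Gaussian $\Gamma$ and typical $u$, the last term is close to $T/2$. Accordingly we put
$$
\beta_u:=\frac{s(u)+T/2}{\sqrt T},
$$
so that the shear places $u$ outside the unit ball roughly when $\langle\Gamma,F_u\rangle\geqslant-\beta_u$.

\subsection{Exceptional configurations}
In this subsection $L$, $x$ and $y$ are random as in Lemma \ref{lemmean}.

\begin{lemma}\label{lemunion}
Let $j\leqslant d-1$. Let $\mathcal{B}$ be a Borel set of $j$-tuples of vectors of depth at most $d^{3/5}$, each tuple having weight at most $K$. Suppose that, for any prescribed lengths, a tuple with independent uniform directions belongs to $\mathcal{B}$ with probability at most $p$. Then $Q_x\cup Q_y$ contains a linearly independent tuple from $\mathcal{B}$ with probability at most $pe^K$.
\end{lemma}

\begin{proof}
By \eqref{depthcount} and integration by parts,
$$
2\int_{s\leqslant d^{3/5}}e^{-w}\,d\Lambda\leqslant2d^{-2}\,\theta\,(1+d^{3/5})\leqslant1 .
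$$
On $\mathcal{B}$ we have $1\leqslant e^K\prod_ie^{-w(u_i)}$. Apply Lemma \ref{lemmean} to the indicator of $\mathcal{B}$ and integrate over the directions first.
\end{proof}

Put $r:=\lceil\ell^2\rceil$ and consider the following events.

\begin{enumerate}[label={\upshape(R\arabic*)}]
\item $P_x\cup P_y$ contains a linearly independent family made of $r$ groups $S_1,\ldots,S_r$, each with at most $2n_0$ members, such that for every $i$ the projection of $S_i$ onto the orthogonal complement of $S_1\cup\cdots\cup S_{i-1}$ is not balanced.
\item $P_x\cup P_y$ contains a linearly independent family made of $n_0$ aligned pairs.
\item $Q_x\cup Q_y$ contains disjoint light sets $I$ and $J$ such that $I\cup J$ is linearly independent, $I$ is balanced, no vector of $I$ is aligned with a vector of $J$, and $\|C_{I,J}\|>d^{-1/10}$.
\end{enumerate}

\begin{lemma}\label{lemrare}
The probability that at least one of {\upshape(R1)--(R3)} occurs is at most $e^{-cd\ell^2}$.
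\end{lemma}

\begin{proof}
In all three cases the family has weight at most $2d/\ell$, and therefore has fewer than $d$ members. By Lemma \ref{lemunion}, it suffices to estimate the probabilities for independent uniform directions and to sum over the sizes of the groups.

For (R1), condition on $S_1,\ldots,S_{i-1}$. They span a subspace of dimension at most $2rn_0\leqslant d/2$, and the normalized projections of the members of $S_i$ are independent and uniform in its complement. Lemma \ref{lembalanced}(ii) gives $p\leqslant e^{-crd}$. There are at most $d^r$ choices of sizes.

For (R2), inequality \eqref{aligned} gives $p\leqslant\exp(-n_0d^{2/3-o(1)})$.

For (R3), condition on $I$ and on the components $b'$ of all $u'\in J$. This decides whether $I$ is balanced and whether alignments occur, so assume that both conditions in (R3) hold. The components $a'$ are now independent and uniform on spheres of radius at most $2$ in $\R^{d-m}$. For unit vectors $\alpha\in\R^I$ and $\gamma\in\R^J$,
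$$
\alpha^{\mathsf T}C_{I,J}\,\gamma=\sum_{u'\in J}\gamma_{u'}\langle a',h_{u'}\rangle,\qquad h_{u'}:=\sum_{u\in I}\alpha_u\,\kappa^2\langle b,b'\rangle\,a .
$$
The coefficient vector in the last sum has norm at most $d^{-1/6}$. Since $I$ is balanced and $a$ is a projection of $u$, we get $|h_{u'}|\leqslant2d^{-1/6}$. By (F1) and the exponential Chebyshev inequality,
$$
\P\left[\alpha^{\mathsf T}C_{I,J}\,\gamma>\tfrac12d^{-1/10}\right]\leqslant\exp\left(-c\,d\cdot d^{1/3}\cdot d^{-1/5}\right)=\exp\left(-c\,d^{17/15}\right).
$$
By (F4), $p\leqslant9^d\exp(-cd^{17/15})$. There are at most $d^2$ choices of sizes.
\end{proof}

\subsection{Good centers and regular lattices}

\begin{defin}
A point $x\in\R^d/L$ is \emph{good} if the following conditions hold.
\begin{enumerate}[label={\upshape(G\arabic*)}]
\item $\card P_x\leqslant\theta e^{2D}$, and $s(u)\geqslant-2\ell$ for all $u\in L-x$.
\item $\left|\frac dm|b|^2-1\right|\leqslant d^{-1/10}$ for all $u\in Q_x$.
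\item $\sum_{u\in Q_x\setminus P_x}\exp\left(-s(u)^2/(16T)\right)\leqslant\frac14$.
\item $-\sum_{u\in P_x}\log\Phi(\beta_u)\leqslant\theta+d/2$.
\item Every subset of $Q_x$ of weight at most $2d/\ell$ is balanced.
\item $\|C_{I,J}\|\leqslant d^{-1/10}$ for all disjoint light sets $I,J\subset Q_x$.
\end{enumerate}
Let $\mathcal{G}$ be the set of good points. We call $L$ \emph{regular} if it has no nonzero vector of length at most $\frac12$, if $\mu(\mathcal{G})\geqslant1/(4\ell)$, and if the pairs $(x,y)$ for which one of (R1)--(R3) occurs have $\mu\times\mu$-measure at most $\exp(-d\ell^{3/2})$.
\end{defin}

\begin{lemma}\label{lemregular}
A random lattice is regular with probability at least $1-\exp(-d^{0.6})$.
\end{lemma}

\begin{proof}
We first treat (G1)--(G4), for an arbitrary lattice, using \eqref{unfold}, \eqref{depthcount} and Markov's inequality.

Condition (G1) fails on a set of measure at most $e^{-D}+\theta d^{-2}$. Where (G1) holds, every $u\in Q_x$ has $|u|^2=1+O(d^{-2/5})$. Hence, by (F1), the set where (G1) holds and (G2) fails has measure at most $2\theta\exp(d^{3/5}-cmd^{-1/5})$. The sum in (G3) has mean at most
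$$
\theta\sum_{j\geqslant\lfloor D\rfloor}e^{j+1-j^2/(16T)}\leqslant\frac1d,
$$
because $D^2/(T\ell)\to\infty$. Thus (G1)--(G3) hold outside a set of measure $o(1/\ell)$.

Since $-\log\Phi(\beta)=\int_\beta^\infty\vf/\Phi$, the left-hand side of (G4) has mean at most
$$
\theta\int_{\R}\frac{\vf(t)}{\Phi(t)}\,e^{t\sqrt T-T/2}\,dt=\theta+\theta\int_{\R}\vf(t)\,\frac{1-\Phi(t)}{\Phi(t)}\,e^{t\sqrt T-T/2}\,dt .
$$
For $t\leqslant0$ we use $\vf(t)/\Phi(t)\leqslant1+|t|$, and for $t\geqslant0$ we use $(1-\Phi(t))/\Phi(t)\leqslant e^{-t^2/2}$. The last integral is then at most $2e^{-T/2}+e^{-T/4}\leqslant3\ell^{-2}$. So the left-hand side of (G4) is at most $(1+1/\ell)\theta\leqslant\theta+d/2$ on a set of measure at least
$$
1-\frac{1+3\ell^{-2}}{1+\ell^{-1}}\geqslant\frac1{2\ell}.
$$

Now let $L$ be random as well. For almost every $x$, no two vectors of $L-x$ are parallel. If (G5) fails, a smallest offending subset is linearly independent by Lemma \ref{lembalanced}(i). Lemmas \ref{lembalanced}(ii) and \ref{lemunion} bound the probability of this by $de^{2d/\ell}e^{-cd}$. By \eqref{aligned} and Lemma \ref{lemunion} with $K=3d^{3/5}$, the set $Q_x$ contains an aligned pair with probability at most $\exp(-d^{2/3-o(1)})$. If (G5) holds and $Q_x$ has no aligned pair, then a failure of (G6) implies (R3). Therefore (G5) or (G6) fails with probability at most $\exp(-d^{0.65})$. By Markov's inequality, these conditions hold outside a set of $\mu$-measure $1/(8\ell)$, except for a set of lattices of probability $8\ell\exp(-d^{0.65})$. For all other lattices, $\mu(\mathcal{G})\geqslant1/(4\ell)$.

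By \eqref{rogers} with $j=1$, a nonzero vector of length at most $\frac12$ exists with probability at most $\theta2^{-d}$. The last condition in the definition of regularity follows from Lemma \ref{lemrare} and Markov's inequality.
\end{proof}

We record what goodness of $x$ implies. By (G1), $\card P_x\leqslant d^{1+o(1)}$. Any $d/(3\ell^2)$ vectors of $P_x$ form a light set, so $P_x$ is a union of $d^{o(1)}$ light sets. By (G1) and (G5), every light $S\subset Q_x$ satisfies
\begin{equation}\label{rip}
\tfrac12|\alpha|^2\leqslant\Big|\sum_{u\in S}\alpha_uu\Big|^2\leqslant2|\alpha|^2,\qquad\alpha\in\R^S .
\end{equation}
By (G1) and (G2), $|F_u|^2=1+O(d^{-1/10})$ for $u\in Q_x$. Together with (G6) and \eqref{decouple}, this gives
\begin{equation}\label{gram}
\|C_{S,S}-I\|\leqslant d^{-1/10+o(1)}\quad\text{if $S\subset Q_x$ is light, or if $S=P_x$.}
\end{equation}

\subsection{Pairs of centers}
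From now on $L$ is a fixed regular lattice. Put $r_0:=\ell^7/\sqrt d$. We call a pair $(x,y)$ \emph{exceptional} if one of (R1)--(R3) occurs, or if $y-x$ or $y+x$ is within distance $r_0$ of $L$. The exceptional pairs have measure at most
\begin{equation}\label{excmeasure}
2\theta r_0^d+\exp(-d\ell^{3/2}).
\end{equation}
This is the source of the constant $\frac12$ in \eqref{thetarange}.

\begin{lemma}\label{lempairs}
Let $x$ and $y$ be good, and suppose that $(x,y)$ is not exceptional. Then we can delete at most $2d/\ell^{12}$ vectors from $P_x\cup P_y$ so that the remaining set $U$ satisfies $\|C_{U,U}-I\|\leqslant d^{-0.08}$.
\end{lemma}

\begin{proof}
The sets $P_x$ and $P_y$ are disjoint, since $x\neq y$. We delete vectors in three steps.

\emph{Step 1: nearly parallel vectors.} We claim that fewer than $d/\ell^{12}$ vectors of $P_y$ lie within distance $\frac15$ of $P_x\cup(-P_x)$. Suppose not. Then there are a sign $\sigma$ and a set $S\subset P_y$ of $j=\lceil d/(2\ell^{12})\rceil$ vectors such that each $u'\in S$ has the form $u'=\sigma u+z$, with $u\in P_x$ and $|z|\leqslant\frac15$. All these vectors $z$ lie in the coset $L-(y-\sigma x)$. As $L$ has no nonzero vector of length at most $\frac12$, they coincide. Moreover $|z|>r_0$, since the pair is not exceptional.

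By (G1), $|u'|^2$ and $|u'-z|^2=|u|^2$ differ by at most $6\ell/d$. Therefore
$$
\langle u',z\rangle\geqslant\tfrac12|z|^2-3\ell/d\geqslant\tfrac14|z|^2,\qquad u'\in S .
$$
The set $S$ is light, so \eqref{rip} yields $j|z|^4/16\leqslant2|z|^2$. Hence $|z|^2\leqslant64\ell^{12}/d<r_0^2$, which is a contradiction.

Delete these vectors of $P_y$, and call the remaining set $U_1$. Any two distinct $u,u'\in U_1$ satisfy $|\hat u\pm\hat u'|\geqslant\frac16$. For vectors from different translates this holds by construction, and for vectors from the same translate it follows from (G5).

\emph{Step 2: linear dependencies.} For a subspace $H$, let $U(H)$ consist of the $u\in U_1$ for which the projection of $\hat u$ onto $H$ has length at most $\frac1{100}$. The normalized projection of such a $u$ onto $H^\perp$ is within $\frac1{50}$ of $\hat u$. So no two of these projections are parallel.

Start with $H=\{0\}$. If some subset of $U(H)$ with at most $2n_0$ members has an unbalanced projection onto $H^\perp$, choose a smallest such subset, add its span to $H$, and repeat. By Lemma \ref{lembalanced}(i), the chosen subset is linearly independent modulo the previous $H$. Since (R1) does not occur, the process stops after fewer than $r$ rounds.

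At that point $\dim H\leqslant2rn_0$, and any $2n_0$ or fewer vectors of $U_2:=U(H)$ are linearly independent. The set $U_1$ is a union of $d^{o(1)}$ balanced sets, so $\|\sum_{u\in U_1}\hat u\hat u^{\mathsf T}\|\leqslant d^{o(1)}$. Summing the squared lengths of the projections onto $H$, we obtain
$$
\card(U_1\setminus U_2)\leqslant10^4\,d^{o(1)}\dim H\leqslant d^{0.99+o(1)}.
$$

\emph{Step 3: aligned pairs.} Take a maximal family of disjoint aligned pairs in $U_2$. It has fewer than $n_0$ pairs, because (R2) does not occur. Delete these pairs, and call the remaining set $U$. In total we have deleted at most $2d/\ell^{12}$ vectors.

Split each of $U\cap P_x$ and $U\cap P_y$ into $d^{0.01+o(1)}$ blocks of at most $n_0$ vectors. Let $I$ be a block of the first set and $J$ a block of the second. Both are light and balanced, their union is linearly independent, and no alignment occurs between them. Since (R3) does not occur, $\|C_{I,J}\|\leqslant d^{-1/10}$. Hence $\|C_{U\cap P_x,\,U\cap P_y}\|\leqslant d^{-0.09+o(1)}$. The two diagonal blocks of $C_{U,U}$ are controlled by \eqref{gram}.
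\end{proof}

\subsection{The second moment}
Let $\Gamma$ be a standard Gaussian $(d-m)\times m$ matrix. In this subsection all probabilities refer to $\Gamma$. For a good point $x$, let $\Pi_x$ be the orthogonal projection onto the span of $\{F_u\colon u\in P_x\}$, and let $E_x$ be the set of matrices $\Gamma$ such that
\begin{align}
-\beta_u\leqslant\langle\Gamma,F_u\rangle&\leqslant\ell&&\text{for all }u\in P_x,\label{eventA}\\
\sqrt T\,\langle\Gamma-\Pi_x\Gamma,F_u\rangle&\geqslant-s(u)/2&&\text{for all }u\in Q_x\setminus P_x.\label{eventB}
\end{align}

\begin{lemma}\label{lemsecond}
Let $\mathcal{E}$ be the set of matrices $\Gamma$ for which
$$
\mu\{x\in\mathcal{G}\colon\Gamma\in E_x\}\geqslant e^{-\theta-2d}.
$$
Then $\P[\Gamma\in\mathcal{E}]\geqslant\exp(-4d/\ell^{10})$.
\end{lemma}

\begin{proof}
For $u\in P_x$ put $\pi_u:=\Phi(\ell)-\Phi(-\beta_u)$, and let $\pi(x):=\prod_{u\in P_x}\pi_u$. By (G1) we have $-\ell/2\leqslant\beta_u\leqslant\ell$. Therefore
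\begin{equation}\label{piu}
\pi_u\geqslant e^{-\ell^2}\qquad\text{and}\qquad\pi_u\geqslant\big(1-e^{-3\ell^2/8}\big)\,\Phi(\beta_u).
\end{equation}
With (G1) and (G4), the second inequality gives $\pi(x)\geqslant\frac12e^{-\theta-d/2}$.

By \eqref{gram} and Lemma \ref{lembox}, the event \eqref{eventA} has probability at least $\pi(x)\exp(-d^{0.93})$. It depends only on $\Pi_x\Gamma$, so it is independent of \eqref{eventB}. Each variable $\langle\Gamma-\Pi_x\Gamma,F_u\rangle$ is centered Gaussian with variance at most $2$. Hence, by (G3), the event \eqref{eventB} has probability at least $\frac34$. Thus
\begin{equation}\label{px}
p_x:=\P[\Gamma\in E_x]\geqslant\tfrac34\,\pi(x)\exp(-d^{0.93})\geqslant e^{-\theta-d}.
\end{equation}

Let $x,y\in\mathcal{G}$ form a pair that is not exceptional, and take $U$ from Lemma \ref{lempairs}. Keep only the conditions \eqref{eventA} with $u\in U$. Then Lemma \ref{lembox} and \eqref{piu} give
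$$
\P[\Gamma\in E_x\cap E_y]\leqslant\exp(d^{0.93})\prod_{u\in U}\pi_u\leqslant\exp\left(d^{0.93}+2d/\ell^{10}\right)\pi(x)\,\pi(y).
$$
By \eqref{px}, the right-hand side is at most $\exp(3d/\ell^{10})\,p_xp_y$. For an exceptional pair we use only $\P[\Gamma\in E_x\cap E_y]\leqslant p_y\leqslant e^{\theta+d}p_xp_y$.

Now define
$$
Y:=\int_{\mathcal{G}}\frac{\mathbf{1}\{\Gamma\in E_x\}}{p_x}\,d\mu(x).
$$
Then $\E Y=\mu(\mathcal{G})\geqslant1/(4\ell)$. By \eqref{thetarange} we have $e^\theta r_0^d\leqslant\ell^{-d}$, so \eqref{excmeasure} yields
$$
\E Y^2\leqslant\exp(3d/\ell^{10})+e^{\theta+d}\left(2\theta r_0^d+\exp(-d\ell^{3/2})\right)\leqslant\exp(3d/\ell^{10})+1 .
$$
By the Paley--Zygmund inequality, $Y\geqslant1/(8\ell)$ with probability at least $\exp(-4d/\ell^{10})$. In view of \eqref{px}, this event implies $\Gamma\in\mathcal{E}$.
\end{proof}

\subsection{Displacing the center}
The next lemma is deterministic. It shows that small errors in the depths can all be corrected at once by moving the center. For a good point $x$, define the tolerances
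$$
\tau_u:=1/\ell\quad(u\in P_x),\qquad\tau_u:=s(u)/4\quad(u\in Q_x\setminus P_x).
$$
In both cases
\begin{equation}\label{tolerance}
w(u)\leqslant3\ell^3\tau_u^2 .
\end{equation}
Put $R:=\sqrt d/\ell^3$, and let $\mathcal{Z}:=B(0,3\sqrt d/\ell^2)\subset\R^d$.

\begin{lemma}\label{lemmove}
Let $x$ be good. Suppose that the numbers $\eta_u\geqslant0$, $u\in Q_x$, satisfy $\sum_{u\in S}\eta_u^2\leqslant R^2/4$ for every light $S\subset Q_x$. Then the points $z\in\mathcal{Z}$ such that
\begin{equation}\label{move}
\langle u,z\rangle\geqslant\eta_u-2\tau_u\quad\text{for all }u\in Q_x
\end{equation}
make up a fraction at least $e^{-2d}$ of the volume of $\mathcal{Z}$.
\end{lemma}

\begin{proof}
Let $z_0$ minimize $\sum_{u\in Q_x}\max(\eta_u-\tau_u-\langle u,z\rangle,0)^2$ over $|z|\leqslant R$. Put
$$
\alpha_u:=\max(\eta_u-\tau_u-\langle u,z_0\rangle,0),\qquad S:=\{u\in Q_x\colon\alpha_u>0\}.
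$$
We show that $S$ is empty.

For $u\in S$ we have $\tau_u<\eta_u-\langle u,z_0\rangle$. If $S'\subset S$ is light, then \eqref{rip} gives
$$
\Big(\sum_{u\in S'}\tau_u^2\Big)^{1/2}\leqslant R/2+\sqrt2\,R\leqslant2R .
$$
By \eqref{tolerance}, the weight of $S'$ is at most $12d/\ell^3<d/(2\ell)$. A single vector of $Q_x$ also has weight less than $d/(2\ell)$. So any further member of $S$ can be added to $S'$ and the set stays light. By induction, $S$ itself is light.

Suppose that $S\neq\emptyset$, and put $h:=\sum_{u\in S}\alpha_uu$. By \eqref{rip}, $|h|\geqslant|\alpha|/\sqrt2>0$. The gradient of the minimized function at $z_0$ is $-2h$, so $z_0=Rh/|h|$. It follows that
$$
\frac{R|\alpha|}{\sqrt2}\leqslant\langle h,z_0\rangle=\sum_{u\in S}\alpha_u\langle u,z_0\rangle\leqslant\sum_{u\in S}\alpha_u\eta_u\leqslant\frac{R|\alpha|}{2},
$$
which is impossible. Thus $\langle u,z_0\rangle\geqslant\eta_u-\tau_u$ for all $u\in Q_x$.

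Let $z'$ be a centered Gaussian vector with covariance $\ell^{-4}I$. The inequality $\langle u,z'\rangle\geqslant-\tau_u$ fails with probability at most $\exp(-\tau_u^2\ell^4/4)$. These probabilities add up to $o(1)$ over $P_x$ by (G1), and to at most $\frac14$ over $Q_x\setminus P_x$ by (G3). Also $\P[|z'|>2\sqrt d/\ell^2]\leqslant\frac14$. So, with probability at least $\frac14$, the point $z_0+z'$ lies in $\mathcal{Z}$ and satisfies \eqref{move}.

The density of $z'$ is at most $(2\pi)^{-d/2}\ell^{2d}$. Hence the points in question have volume at least $\frac14(2\pi)^{d/2}\ell^{-2d}$. The volume of $\mathcal{Z}$ is at most $(2\pi e)^{d/2}3^d\ell^{-2d}$, and the ratio is at least $\frac14(3\sqrt e)^{-d}\geqslant e^{-2d}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmvolume}}
We continue with $\theta$ as in \eqref{thetarange} and with a regular lattice $L$. By Lemma \ref{lemsecond}, (F3) and (F2), the following two statements hold for $\Gamma$ except with probability $\exp(-d/(5\ell^8))+2e^{-m/2}$.
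\begin{enumerate}[label={\upshape(\alph*)}]
\item $\Gamma=\Gamma_0+\Delta$, where $\Gamma_0\in\mathcal{E}$ and $|\Delta|\leqslant\sqrt d/\ell^4$.
\item All singular values of $\Gamma$ lie within $2\sqrt m$ of $\sqrt{d-m}$.
\end{enumerate}
Fix such a $\Gamma$ and write $g=g_\Gamma$. By (b), $\|g-I\|\leqslant2\sqrt{T/m}=d^{-1/2+o(1)}$.

Let $x$ be a good point with $\Gamma_0\in E_x$. By (b) and (G2), for $u\in Q_x$ the last term of \eqref{shear} is at least
\begin{equation}\label{drift}
\frac T2\left(1-2\sqrt{\frac m{d-m}}\right)^2\left(1-d^{-1/10}\right)\geqslant\frac T2-\frac1\ell .
\end{equation}
Define
$$
\eta_u:=\begin{cases}\sqrt T\,|\langle\Delta,F_u\rangle|,&u\in P_x,\\[2pt]\sqrt T\,|\langle\Delta+\Pi_x\Gamma_0,F_u\rangle|,&u\in Q_x\setminus P_x.\end{cases}
$$
Combining \eqref{shear} and \eqref{drift} with \eqref{eventA} and \eqref{eventB} for $\Gamma_0$, we get
\begin{equation}\label{almost}
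s(gu)\geqslant\begin{cases}-1/\ell-\eta_u,&u\in P_x,\\[2pt]s(u)/2-\eta_u,&u\in Q_x\setminus P_x.\end{cases}
\end{equation}

We check the hypothesis of Lemma \ref{lemmove}. Let $S\subset Q_x$ be light. By \eqref{gram}, the vector $(\langle\Delta,F_u\rangle)_{u\in S}$ has norm at most $2|\Delta|$. Next, write $\Pi_x\Gamma_0=\sum_{u\in P_x}\alpha_uF_u$. By \eqref{eventA} and \eqref{gram},
$$
|\alpha|\leqslant2\ell\,(\card P_x)^{1/2}\leqslant d^{1/2+o(1)}.
$$
Since $P_x$ is a union of $d^{o(1)}$ light sets, (G6) gives $\|C_{S\setminus P_x,\,P_x}\|\leqslant d^{-1/10+o(1)}$. So the vector $(\langle\Pi_x\Gamma_0,F_u\rangle)_{u\in S\setminus P_x}$ has norm at most $d^{2/5+o(1)}$. Altogether,
$$
\Big(\sum_{u\in S}\eta_u^2\Big)^{1/2}\leqslant\sqrt T\left(\frac{2\sqrt d}{\ell^4}+d^{2/5+o(1)}\right)\leqslant\frac R2 .
$$
By Lemma \ref{lemmove}, a fraction at least $e^{-2d}$ of the points $z\in\mathcal{Z}$ satisfy \eqref{move}.

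For such a $z$, consider the center
$$
y(x,z):=gx-\frac1d\,(g^{\mathsf T})^{-1}z\ \in\ \R^d/gL .
$$
The vectors of $gL-y(x,z)$ are $\tilde u:=gu+\frac1d(g^{\mathsf T})^{-1}z$ with $u\in L-x$. Expanding the square shows that
$$
s(\tilde u)\geqslant s(gu)+\langle u,z\rangle .
$$
By \eqref{move} and \eqref{almost}, we have $s(\tilde u)\geqslant-3/\ell$ for $u\in P_x$, and $s(\tilde u)\geqslant0$ for $u\in Q_x\setminus P_x$. If $u\notin Q_x$, then $|u|\geqslant1+\frac12d^{-2/5}$, and so
$$
|\tilde u|\geqslant\left(1-d^{-1/2+o(1)}\right)|u|-d^{-1/2}\geqslant1 .
$$
Therefore
\begin{equation}\label{hole}
\dist(y(x,z),gL)^2\geqslant1-\frac6{d\ell}.
\end{equation}

Since $\Gamma_0\in\mathcal{E}$, the points $x$ considered above have measure at least $e^{-\theta-2d}$. For each fixed $z$, the map $x\mapsto y(x,z)$ carries the uniform measure on $\R^d/L$ to the uniform measure on $\R^d/gL$. By Fubini's theorem, the points at squared distance at least $1-6/(d\ell)$ from $gL$ have measure at least $e^{-\theta-4d}$. That is,
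\begin{equation}\label{final}
V(gL,\theta')\geqslant e^{-\theta-4d},\qquad\theta':=\theta\left(1-\frac6{d\ell}\right)^{d/2}.
\end{equation}

Now let $L$ be random and independent of $\Gamma$. Because $\det g_\Gamma=1$, the lattice $g_\Gamma L$ has the same distribution as $L$. Lemma \ref{lemregular} and the bound for the failure of (a) and (b) show that \eqref{final} holds with probability at least $1-e^{-\sqrt d}$.

Finally, let $\theta'$ be any number with $1\leqslant\theta'\leqslant\frac12d\ell-9d\log\ell$, and define $\theta$ by the relation in \eqref{final}. Then $\theta'\leqslant\theta\leqslant\theta'/(1-3/\ell)\leqslant\theta'+2d$. So $\theta$ satisfies \eqref{thetarange}, and $e^{-\theta-4d}\geqslant e^{-\theta'-6d}$. \hfill$\Box$

\subsection{Proofs of Theorem \ref{thmradius} and Corollary \ref{cortorus}}
If $V(L,\theta)>0$, then $\Theta(L)>\theta$. Hence Theorem \ref{thmradius} follows from Theorem \ref{thmvolume} with the largest allowed $\theta$.

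For the corollary, let $L_z:=\Z^d+\Z z/N$. The covering radius of $X_N(z)$ in $\mathbb{T}^d$ equals $\rho(L_z)$, and therefore
$$
\Theta(L_z)=N\upsilon_d\,\rho(X_N(z),\mathbb{T}^d)^d .
$$
The dual of $L_z$ is uniformly distributed among the sublattices of index $N$ in $\Z^d$. Goldstein and Mayer \cite{GM} proved that these sublattices, rescaled to covolume one, converge in distribution to a random lattice as $N\to\infty$ through the primes. Duality is continuous and preserves the invariant measure, so the same is true of $L_z$. The function $\Theta$ is continuous, and thus $\{\Theta>t\}$ is open. It follows that $\liminf_N\P[\Theta(L_z)>t]\geqslant\P[\Theta(L)>t]$ for every $t$, and Theorem \ref{thmradius} completes the proof. \hfill$\Box$

\end{document}
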